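\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\1}{{\bf 1}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\Wc}{{\mathcal W}}
\newcommand{\Jg}{{\mathfrak J}}
\newcommand{\Sg}{{\mathfrak S}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Gt}{\widetilde G}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
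\newcommand{\de}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ie}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Unitary representations of classical Banach-Lie groups]
{Unitary representations of the noncompact classical Banach-Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all the continuous unitary representations of the ten families of noncompact classical Banach-Lie groups of infinite real rank associated with a separable norm ideal, and of their covering groups. No admissibility or smoothness is assumed. Each representation is uniquely a direct sum of theta lifts of representations of the canonical commutation relations, covariant under finite-dimensional classical groups, and the lifting is an equivalence of categories. Nontrivial representations exist if and only if the ideal consists of Hilbert-Schmidt operators. For no ideal can a nonzero representation be assembled from the minimal principal series of the finite-dimensional subgroups.
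\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

The purpose of this paper is to determine all the continuous unitary representations of the noncompact classical Banach-Lie groups of infinite real rank. These groups come in ten families, labeled A, AI, AII, AIII, B, BI, BII, C, CI, and CII. They were attached to the Schatten ideals $\Sg_p$ by de la Harpe \cite{Ha72}, and they make sense for every separable norm ideal $\Jg$. Belti\c t\u a \cite{Be09} constructed Iwasawa decompositions for them and for their coverings when $\Jg$ has nontrivial Boyd indices, as a preparation for the construction of principal series representations. Our results show which unitary representations these groups have, and what remains of the principal series.

Let $G_\Jg$ be the identity component of one of these groups and $\Gt_\Jg$ its universal covering. By a \emph{representation} we mean a strongly continuous unitary representation on a separable Hilbert space. Each family has a countable set $\Wc$ of dual forms. A form $\gamma\in\Wc$ has a finite-dimensional isometry group $H_\gamma$, and it determines a real symplectic pre-Hilbert space $E_\gamma$ on which $H_\gamma$ and the finite matrices in $G_\Jg$ act and commute. A \emph{covariant Weyl system} over $\gamma$ consists of a representation $\rho$ of the canonical commutation relations over $E_\gamma$, a representation of $H_\gamma$ which implements the action on $E_\gamma$, and a twist by determinants. Such a system carries an oscillator representation of the finite matrices, and we call it \emph{$\Jg$-continuous} if that representation extends to $\Gt_\Jg$. Its \emph{theta lift} $\Theta_\gamma$ is the space of $H_\gamma$-invariant vectors, taken in a generalized sense if $H_\gamma$ is not compact. The precise definitions are in Sections \ref{groups} and \ref{weyl}.

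\begin{theorem}\label{main}
The following assertions hold for each of the ten families and every separable norm ideal $\Jg$.
\begin{itemize}
\item[{\rm(a)}] If $\Kc_\gamma$ is a $\Jg$-continuous covariant Weyl system over $\gamma$ for each $\gamma\in\Wc$, then $\bigoplus_{\gamma}\Theta_\gamma(\Kc_\gamma)$ is a representation of $\Gt_\Jg$. Every representation of $\Gt_\Jg$ is equivalent to one of this form.
\item[{\rm(b)}] The functor $\Theta_\gamma$ maps the intertwining operators between two systems bijectively onto the intertwining operators between their lifts. Lifts from different forms are disjoint.
\item[{\rm(c)}] In a $\Jg$-continuous system, $\rho$ is strongly continuous with respect to the Hilbert norm of $E_\gamma$. If $\Jg=\Sg_1$, this condition is also sufficient.
\item[{\rm(d)}] Every representation of $\Gt_\Jg$ is contained in a direct sum of oscillator representations of $\Gt_\Jg$.
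\end{itemize}
\end{theorem}

Thus the unitary dual of $\Gt_{\Sg_1}$ is parameterized by a form $\gamma$, a character, and the class of an irreducible $H_\gamma$-covariant continuous representation of the commutation relations over the completion of $E_\gamma$. The duals of all the groups $\Gt_\Jg$, and of their quotients, are subsets of this one. The next theorem tells us when they are nontrivial. It also shows that one cannot expect a smooth list of parameters, just as there is none for the commutation relations \cite{GW54}.

\begin{theorem}\label{threshold}
The following conditions are equivalent:
\begin{itemize}
\item[{\rm(i)}] $\Jg\subseteq\Sg_2$;
\item[{\rm(ii)}] $\Gt_\Jg$ has a nontrivial representation;
\item[{\rm(iii)}] $G_\Jg$ has a faithful representation;
\item[{\rm(iv)}] $G_\Jg$ has a representation which is not of type {\rm I}.
\end{itemize}
\end{theorem}

In particular, for $2<p<\infty$ the groups $\Gt_{\Sg_p}$ have Iwasawa decompositions but no nontrivial unitary representations. For the remaining ideals only degenerate series survive. To state this, let $\Gt(n)$ be the simply connected finite-dimensional groups that approximate $\Gt_\Jg$.

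\begin{corollary}\label{principal}
Let $\pi$ be a nonzero representation of $\Gt_\Jg$. For all large $n$, the restriction of $\pi$ to $\Gt(n)$ is not contained in any direct integral of representations unitarily induced from a minimal parabolic subgroup.
\end{corollary}

Earlier work on the noncompact groups concerns special classes of representations. Ol'shanski\u\i\ \cite{Ol90} used Howe duality to construct the known \emph{admissible} representations of the direct limit groups, that is, representations generated by vectors which are fixed by large compact subgroups. Nessonov \cite{Nes97} classified the admissible representations of the three complex families. Pickrell \cite{Pi90} found the Hilbert-Schmidt threshold for spherical functions and determined the separable representations of the restricted groups for $p>2$. Neeb \cite{Nee14} proved that the groups consisting of arbitrary bounded operators, such as $\GL({\mathcal H})$, have only trivial separable representations. The groups in these last two results contain a full orthogonal or unitary group, and this is what supplies fixed vectors. In a representation of $\Gt_\Jg$ nothing guarantees such vectors. There may even be no differentiable vectors (Example~\ref{product}), so the theory of highest weight representations \cite{Nee98} does not apply either. The principal series of Wolf \cite{Wo05} belong to the direct limit groups, where no continuity in an ideal norm is required.

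Our methods start from Howe's notion of rank \cite{Ho82} and from the description of the low rank representations of finite-dimensional classical groups by Li \cite{Li89} and Scaramuzzi \cite{Sc90}. The lift in Section~\ref{weyl} is modeled on the Schr\"odinger realization of the stable range theta correspondence, and can be viewed as Rieffel induction (compare \cite{La94}). The idea of shifting the indices and restricting to a subgroup of Jacobi type appears in \cite{Nes97}, where it depends on Ol'shanski\u\i's results on admissibility. Three additional facts make it possible to treat all representations: norm continuity alone forces the rank to be finite (Proposition~\ref{finite}), it provides a substitute for the shift (Lemma~\ref{room}), and it can be read off from the Weyl operators (Propositions \ref{tracecont} and \ref{jacobi}). Some auxiliary facts on continuity are collected in Appendix~\ref{app}.

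We do not treat the groups of compact type or of finite real rank. For $\Sg_1\subsetneq\Jg\subseteq\Sg_2$ we do not have a criterion for $\Jg$-continuity as simple as the one in Theorem~\ref{main}(c).

\subsection*{A representation which is not of type I}

We begin with a sample of the representations that have to be accounted for. It is a thermal version of the Gaussian representation in \cite{Sh62}; see \cite{Bo80} for related phenomena in the compact case.

\begin{proposition}\label{thermal}
Let $\Vc$ be a real separable Hilbert space and $\GL_2(\Vc)$ the group of invertible operators in $\1+\Sg_2$. For $g\in\GL_2(\Vc)$ put
\[
B(g)=\1+\tfrac12\bigl(|g|^{1/2}-|g|^{-1/2}\bigr)^2+\tfrac12|g|^{-1/2}(g-\1)^t(g-\1)|g|^{-1/2}.
\]
Then $\varphi(g)=(\det B(g))^{-1/2}$ is a continuous positive definite function. Let $L$ be a subgroup of $\GL_2(\Vc)$ which contains a group $A$ of orthogonal operators isomorphic to the infinite alternating group. Then the cyclic representation of $L$ defined by $\varphi$ is faithful and is not of type {\rm I}.
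\end{proposition}

\begin{proof}
The operator $B(g)-\1$ is positive, depends continuously on $g$ in the trace norm, and vanishes only for $g=\1$. Hence $\varphi$ is continuous and $\varphi(g)<1$ for $g\ne\1$. The kernel
\[
K(x,y)=(2\pi)^{-m/2}\exp\bigl(-(|x|^2+|y|^2+|x-y|^2)/4\bigr)
\]
defines a positive operator of trace one on $L^2(\RR^m)$. The resulting state of the natural representation of $\GL(m,\RR)$ is $|\det g|^{1/2}\int K(x,gx)\,\de x=\varphi(g)$. Finite matrices are dense, so $\varphi$ is positive definite. The cyclic representation $\pi$ of $L$ is faithful because $\varphi(g)\neq1$ for $g\ne\1$.

Suppose that $M=\pi(L)''$ is of type I. Let $d$ be the density of the state $\varphi$ with respect to a faithful normal semifinite trace. Since $\varphi$ is invariant under conjugation by $A$, the spectral projection $e_t$ of $d$ for $[t,\infty)$ commutes with $\pi(A)$. For $t>0$ the algebra $e_tMe_t$ is finite of type I, so it has a separating family of finite-dimensional representations. The group $A$ has no nontrivial representation of finite dimension. Hence $\pi(a)e_t=e_t$ for all $t>0$ and $a\in A$. This gives $\varphi(a)=1$, a contradiction.
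\end{proof}

\section{Classical Banach-Lie groups and their Lie algebras}\label{groups}

In this section we fix matrix models in which the ten families can be treated simultaneously. Let $D$ be a real algebra with involution and $\eps$ a sign, taken from the following table. Here $\FF=\CC,\RR,\HH$ for the types A, AI, AII, respectively. The last two columns are explained below.

\begin{center}
\begin{tabular}{l|l|r|l|l}
type & $D$ and its involution & $\eps$ & $G(n)$ & $H_\gamma$\\ \hline
A, AI, AII & $\FF\times\FF^{\rm op}$, flip & $-1$ & $\GL(2n,\FF)^\circ$ & $\GL(k,\FF)$\\
AIII & $\CC$, conjugation & $-1$ & ${\rm U}(n,n)$ & ${\rm U}(p,q)$\\
B & $\CC$, identity & $1$ & ${\rm SO}(2n,\CC)$ & $\Sp(k,\CC)$, $k$ even\\
BI & $\RR$, identity & $1$ & ${\rm SO}(n,n)^\circ$ & $\Sp(k,\RR)$, $k$ even\\
BII & $\HH$, conjugation & $-1$ & ${\rm O}^*(4n)$ & $\Sp(p,q)$\\
C & $\CC$, identity & $-1$ & $\Sp(2n,\CC)$ & ${\rm O}(k,\CC)$\\
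CI & $\RR$, identity & $-1$ & $\Sp(2n,\RR)$ & ${\rm O}(p,q)$\\
CII & $\HH$, conjugation & $1$ & $\Sp(n,n)$ & ${\rm O}^*(2k)$
\end{tabular}
\end{center}

For a matrix $a$ over $D$, let $a^\star$ be its transpose with the involution applied to each entry. If $a$ is square, $\tr a$ is its trace as a real linear operator on columns. Then $\tr(ab)=\tr(ba)$ and $\tr a^\star=\tr a$.

\begin{definition}
For $I\subseteq\NN=\{1,2,\dots\}$ let $\Bc(I)$ be the space of finitely supported $I\times I$ matrices $b$ over $D$ with $b^\star=-\eps b$. Let $\g(I)$ be the real Lie algebra of finitely supported matrices
\begin{equation}\label{abc}
\begin{pmatrix}a&b\\ c&-a^\star\end{pmatrix},\qquad b,c\in\Bc(I).
\end{equation}
For finite $I$ this is the Lie algebra of the group defined by $g^\star Sg=S$, where $S=\left(\begin{smallmatrix}0&\1\\ \eps\1&0\end{smallmatrix}\right)$. We denote the identity component of that group by $G(I)$ and its universal covering by $\Gt(I)$. For infinite $I$, $\Gt(I)$ is the direct limit over the finite subsets. We write $n$ in place of $\{1,\dots,n\}$, and we put $\g=\g(\NN)$ and $\Gt=\Gt(\NN)$. A representation of $\Gt$ is required to be continuous on each $\Gt(n)$.

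The symbol $\exp$ refers to the simply connected groups. For $b\in\Bc(I)$ put ${\bf n}(b)=\exp\left(\begin{smallmatrix}0&b\\0&0\end{smallmatrix}\right)$. These elements form an abelian group $N(I)$.
\qed
\end{definition}

If $D=\FF\times\FF^{\rm op}$, an element of $\Bc(I)$ amounts to an arbitrary matrix over $\FF$, and its rank means the rank of that matrix.

\begin{remark}\label{facts}
We shall use the following elementary facts.
\begin{itemize}
\item[(1)] The groups $\Gt(I)$ and $\Gt(J)$ commute if $I\cap J=\emptyset$.
\item[(2)] If $a\in\GL(n,D)^\circ$, then ${\rm diag}(a,(a^\star)^{-1})\in G(n)$, and any lift $\tilde a$ of this matrix satisfies $\tilde a\,{\bf n}(b)\tilde a^{-1}={\bf n}(aba^\star)$. In particular, the even permutations of the indices act on $\Gt$ by inner automorphisms.
\item[(3)] For $n\ge3$ the algebra $\g(n)$ is reductive, and its commutator algebra is simple and contains the Lie algebra of $N(n)$. So a representation of $\Gt$ is trivial on $N(\NN)$ if and only if it is trivial on the commutator subgroup. We call such representations \emph{abelian}. The space $\g/[\g,\g]$ has dimension at most two, and the projection onto it is given by a trace.\qed
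\end{itemize}
\end{remark}

\begin{definition}
Let $\Jg=\Sg_\Phi^{(0)}$ be the separable norm ideal defined by a symmetric norming function $\Phi$ (see \cite{GK69}). Regard $\g$ as an algebra of operators on the real Hilbert space $\Vc=\ell^2(\NN;D)\oplus\ell^2(\NN;D)$. We denote by $\g_\Jg$ its completion in the norm $\|\cdot\|_\Jg$, and by $G_\Jg$ the corresponding connected Banach-Lie group of operators.

A representation $\pi$ of $\Gt$ is \emph{$\Jg$-continuous} if for every vector $\xi$ we have
\begin{equation}\label{cont}
\pi(\exp x)\xi\to\xi\quad\text{as }x\in\g,\ \|x\|_\Jg\to0.
\end{equation}
The same terminology applies to the groups $\Gt(I)$.
\qed
\end{definition}

Passing between real, complex, and quaternionic realizations only repeats each singular value a bounded number of times. So the $G_\Jg$ are the identity components of the groups considered in \cite[Sections 4--6]{Be09}. By Lemma~\ref{extend}, the representations of $\Gt_\Jg$ are the same as the $\Jg$-continuous representations of $\Gt$, and from now on we work with the latter. Since $\|x\|_\Jg\le\|x\|_1$, they are all $\Sg_1$-continuous. Each $\Ad g$ is bounded for $\|\cdot\|_\Jg$, so the vectors satisfying \eqref{cont} form a closed invariant subspace. Thus it is enough to check \eqref{cont} on a cyclic vector.

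\section{Weyl systems and theta lifts}\label{weyl}

\subsection*{Preliminaries on Weyl systems}

Let $\Wc$ be a set of representatives for the congruence classes of invertible matrices $\gamma\in\Bc(k)$, $k\ge0$. By the usual normal forms, we may choose them with $\gamma^\star\gamma=\1$. In this section we fix $\gamma\in\Wc$, of size $k$, and put
\[
H=H_\gamma=\{h\in\GL(k,D)\mid h^\star\gamma h=\gamma\}=\{h\in\GL(k,D)\mid h\gamma h^\star=\gamma\}.
\]
This is a unimodular group, listed in the table above.

Let $E(I)$ be the space of columns $v=(v^+,v^-)$, where $v^\pm$ are finitely supported $I\times k$ matrices over $D$. We equip it with the Euclidean norm $\|v\|_2$ and the symplectic form
\[
\omega(v,w)=2\eps\tr(\gamma v^\star Sw).
\]
Put $E=E_\gamma=E(\NN)$. The groups $G(n)$ and $H$ act symplectically on $E$ by $v\mapsto gv$ and $v\mapsto vh^{-1}$.

A \emph{Weyl system} over $\gamma$ is a map $\rho$ from $E$ to the unitary operators on a separable Hilbert space, strongly continuous on each $E(n)$, such that
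\[
\rho(v)\rho(w)=\ee^{-\ie\omega(v,w)/2}\rho(v+w).
\]
It is \emph{$\ell^2$-continuous} if it is strongly continuous on $(E,\|\cdot\|_2)$. We write $\rho(tv)=\ee^{\ie tR(v)}$ with $R(v)$ self-adjoint.

We recall two classical results (see \cite[Chapters 1 and 4]{Fo89}). First, for finite $I$ let $X(I)$ be the space of $k\times I$ matrices over $D$. By the Stone-von Neumann theorem, $\rho|_{E(I)}$ is a multiple of the irreducible system on $L^2(X(I))$ given by
\begin{equation}\label{schr}
\rho(v^+,0)f(y)=\ee^{2\ie\tr(yv^+)}f(y),\qquad
\rho(0,v^-)f(y)=f(y-\gamma(v^-)^\star).
\end{equation}
Second, the universal covering of $\Sp(E(I))$ has a unique representation $\Omega_\rho$ with values in $\rho(E(I))''$ such that $\Omega_\rho(g)\rho(v)\Omega_\rho(g)^{-1}=\rho(gv)$. It takes the one-parameter group of transvections in a direction $w$ to the operators $\ee^{\ie aR(w)^2}$, $a\in\RR$.

By uniqueness these representations are compatible as $I$ grows, and they pull back to a representation $\Omega_\rho$ of $\Gt$. In the model \eqref{schr} we have
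\begin{equation}\label{moment}
\Omega_\rho({\bf n}(b))f(y)=\ee^{\ie\tr(y^\star\gamma y\,b)}f(y),\qquad b\in\Bc(I).
\end{equation}
Uniqueness also shows that, for $h\in H$, the Weyl systems $\rho$ and $v\mapsto\rho(vh)$ give the same representation of $\Gt$. Indeed, $h$ centralizes the image of $\g$.

\begin{definition}
A \emph{covariant Weyl system} over $\gamma$ is a Hilbert space $\Kc$ with a Weyl system $\rho$, a representation $U$ of $H$ such that
\[
U(h)\rho(v)U(h)^{-1}=\rho(vh^{-1}),
\]
and an abelian representation $\sigma$ of $\Gt$ which commutes with $\rho$ and $U$. An intertwining operator between two systems is a bounded operator which intertwines all three. The \emph{oscillator representation} is $\sigma\Omega_\rho\colon g\mapsto\sigma(g)\Omega_\rho(g)$; it commutes with $U$. The system is \emph{$\Jg$-continuous} if its oscillator representation is.
\qed
\end{definition}

We also use the name oscillator representation for $\sigma\Omega_\rho$ when no $U$ is given. In an irreducible system, $\sigma$ is a character by Schur's lemma.

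\subsection*{Theta lifts}

Let $\Kc$ be a covariant Weyl system and let $I$ be finite with $|I|\ge k$. Write $\Kc=L^2(X(I);\Kc_I)$, with $\rho|_{E(I)}$ given by \eqref{schr}. The restriction of $\sigma\Omega_\rho$ to $\Gt(\NN\setminus I)$ commutes with $\rho(E(I))$, so it acts on the values $\Kc_I$. The substitution $f(y)\mapsto f(h^{-1}y)$ is unitary and transforms $\rho|_{E(I)}$ in the same way as $U(h)$ does. Therefore
\[
(U(h)f)(y)=U_I(h)f(h^{-1}y)
\]
for a representation $U_I$ of $H$ on $\Kc_I$. This formula makes sense for all measurable $f$.

The right invertible matrices form an open conull subset $X(I)^\circ$ of $X(I)$, on which $H$ acts freely and properly. Fix a Haar measure on $H$ and a continuous function $c>0$ on $X(I)^\circ$ such that $\int_Hc(hy)\,\de h=1$ for all $y$. Let $\Theta_I$ be the Hilbert space of classes of measurable functions $f\colon X(I)\to\Kc_I$ such that
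\[
U(h)f=f\quad\text{for all }h\in H,\qquad
\|f\|^2:=\int c(y)\|f(y)\|^2\,\de y<\infty.
\]
By Fubini's theorem and unimodularity, the norm does not change if $c$ is replaced by any nonnegative Borel function with the same orbital integrals almost everywhere. If $Y_I\subseteq X(I)^\circ$ is a Borel cross-section for $H$, with the quotient measure, then
\begin{equation}\label{section}
\Theta_I=L^2(Y_I;\Kc_I).
\end{equation}

For $I\subseteq I'$ we have $\Kc_I=L^2(X(I'\setminus I);\Kc_{I'})$, and the function $c$ chosen for $I$ can also be used for $I'$. So Fubini's theorem identifies $\Theta_I$ with $\Theta_{I'}$. We denote the resulting single space by $\Theta_\gamma(\Kc)$. The group $\Gt(\NN\setminus I)$ acts on $\Theta_I$ through the action of $\sigma\Omega_\rho$ on the values. Two such actions, for $I_1$ and $I_2$, agree where both are defined, as one sees in $\Theta_{I_1\cup I_2}$. Each $\Gt(n)$ lies in some $\Gt(\NN\setminus I)$, so we obtain a representation of $\Gt$.

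\begin{definition}
This representation is the \emph{theta lift} of $\Kc$. An intertwining operator between two systems commutes with \eqref{schr}, so it acts on the values and induces an intertwining operator between the lifts. This makes $\Theta_\gamma$ a linear functor which preserves adjoints and direct sums.
\qed
\end{definition}

If $H$ is compact, the lift is just the action of $\sigma\Omega_\rho$ on the $H$-invariant vectors. In all cases $N(I)$ acts on $\Theta_I$ by formula \eqref{moment}. To see this, compute in $\Theta_{I\cup J}$ with $J$ disjoint from $I$ and $|J|\ge k$.

\begin{proposition}\label{full}
The functor $\Theta_\gamma$ is bijective on spaces of intertwining operators.
\end{proposition}

\begin{proof}
By taking direct sums, it is enough to consider the commutants of a single system $\Kc$ and of its lift $\pi$. The vectors $af$, with $a\in C_c(X(I)^\circ)$ and $f\in\Theta_I$, belong to $\Kc$ by properness, and they are total in $\Kc$ by \eqref{section}. If $\widehat T$ commutes with the system and $T=\Theta_\gamma(\widehat T)$, then
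\begin{equation}\label{hat}
\widehat T(af)=a\,Tf.
\end{equation}
This proves injectivity.

Now let $T$ commute with $\pi$. For $y\in X(I)^\circ$ the kernel of $y$ is the radical of the form $y^\star\gamma y$. Hence two elements of $X(I)^\circ$ which give the same form differ by an element of $H$. So $y\mapsto y^\star\gamma y$ is injective on $Y_I$, and \eqref{moment} shows that $\pi(N(I))''=L^\infty(Y_I)$. Therefore $T$ is decomposable in \eqref{section}, and is given by a bounded measurable field $T(y)$. Extend this field to $X(I)^\circ$ by
\[
T(hy)=U_I(h)T(y)U_I(h)^{-1}.
\]
It defines an operator $\widehat T_I$ on $\Kc$ which commutes with $U$ and with $\rho(v^+,0)$ for $v^+$ supported in $I$. It satisfies \eqref{hat} whenever $a$ is a bounded Borel function with $af\in\Kc$. If $I\subseteq I'$, we may apply this for $I'$ to the functions in $C_c(X(I)^\circ)$, and we get $\widehat T_{I'}=\widehat T_I$. So there is a single operator $\widehat T$, and it commutes with every $\rho(v^+,0)$.

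Given $g\in\Gt(n)$, choose $I$ disjoint from $\{1,\dots,n\}$. Then $(\sigma\Omega_\rho)(g)(af)=a\,\pi(g)f$, so $\widehat T$ commutes with $(\sigma\Omega_\rho)(g)$ by \eqref{hat}. Consequently $\widehat T$ commutes with $\rho(g(v^+,0))$. These vectors include $(v^+,cv^+)$ for all $c\in\Bc(\NN)$, so they span $E$. Thus $\widehat T$ commutes with $\rho$, hence with $\Omega_\rho$, and hence with $\sigma$. Finally \eqref{hat} gives $\Theta_\gamma(\widehat T)=T$.
\end{proof}

\begin{lemma}\label{induced}
Let $\rho_0$ be a Weyl system on $\Kc_0$ and $\sigma_0$ an abelian representation which commutes with it. On $\Kc=L^2(H;\Kc_0)$ let $U$ act by left translations, and put
\[
(\rho(v)F)(h)=\rho_0(vh)F(h),\qquad\sigma=\1\otimes\sigma_0.
\]
Then $\Kc$ is a covariant Weyl system. Its oscillator representation is a multiple of $\sigma_0\Omega_{\rho_0}$, and its theta lift is equivalent to $\sigma_0\Omega_{\rho_0}$. If $\rho_0$ is $\ell^2$-continuous, then so is $\rho$.
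\end{lemma}

\begin{proof}
Covariance is immediate, and the last assertion follows by dominated convergence. We have $\Omega_\rho=\1\otimes\Omega_{\rho_0}$ by the remark after \eqref{moment}. Using \eqref{schr} for $\rho_0$, regard the vectors of $\Kc$ as functions of $(h,y_0)\in H\times X(I)$. Then $\rho|_{E(I)}$ takes the form \eqref{schr} in the variable $y=hy_0$. The $U$-invariant functions are the functions $f$ of $y_0$ alone, and their squared norm in $\Theta_I$ is
\[
\iint c(hy_0)\|f(y_0)\|^2\,\de h\,\de y_0=\int\|f(y_0)\|^2\,\de y_0.
\]
This identifies $\Theta_I$ with $\Kc_0$, independently of $I$ and equivariantly for $\Gt(\NN\setminus I)$.
\end{proof}

\subsection*{Continuity of theta lifts}

\begin{proposition}\label{liftcont}
A covariant Weyl system is $\Jg$-continuous if and only if its theta lift is.
\end{proposition}

\begin{proof}
On $\Gt(\NN\setminus I)$, the oscillator representation and the lift are both nonzero multiples of the representation on $\Kc_I$. Now apply Lemma~\ref{local}.
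\end{proof}

\begin{proposition}\label{tracecont}
If $\rho$ is $\ell^2$-continuous, then $\sigma\Omega_\rho$ is $\Sg_1$-continuous.
\end{proposition}

\begin{proof}
By Remark~\ref{facts}(3) we may assume that $\sigma$ is trivial. Choose a Euclidean structure on $E(1)$ for which $\omega$ is given by an orthogonal complex structure $J$, and use it at every index. Below, $C$ denotes constants independent of $n$. An element $x\in\g(n)$ acts on $E(n)$ with trace norm at most $C\|x\|_1$.

Let $\|x\|_1$ be small. The Campbell-Hausdorff series in $\Sg_1$ gives the polar decomposition $\exp x=\exp x'\exp x''$ in the covering of $\Sp(E(n))$. Here $x'$ is skew-symmetric and commutes with $J$, $x''$ is symmetric and anticommutes with $J$, and $\|x'\|_1+\|x''\|_1\le C\|x\|_1$. By the spectral theorem, each of $x'$ and $x''$ is a direct sum of operators $x_j$ on mutually orthogonal planes $\RR u_j+\RR Ju_j$, where $\|u_j\|=1$ and $\sum\|x_j\|\le C\|x\|_1$.

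In such a plane, the generators of the transvections in the directions $u_j$, $Ju_j$, and $u_j+Ju_j$ form a basis of ${\mathfrak{sl}}(2,\RR)$. Using coordinates of the second kind, we write $\exp x_j$ as a product of three such transvections, with parameters bounded by $C\|x_j\|$. Different planes commute. Therefore $\Omega_\rho(\exp x)$ is a product of six operators of the form
\[
V=\exp\Bigl(\ie\sum_ja_jR(w_j)^2\Bigr),
\]
where the $w_j$ are unit vectors, $\omega(w_i,w_j)=0$, and $\sum|a_j|\le C\|x\|_1$.

The $R(w_j)$ commute, so we can put $Q=\sum|a_j|R(w_j)^2$. We use Gaussian averaging, as in the Minlos-Sazonov theorem. Let $v=\sum_j\zeta_j|a_j|^{1/2}w_j$, with independent standard normal variables $\zeta_j$. Then ${\mathbb E}\rho(v)=\ee^{-Q/2}$ and ${\mathbb E}\|v\|^2=\sum|a_j|$. The functional calculus gives $|V-\1|\le\min(Q,2)\le4(\1-\ee^{-Q/2})$. Hence for a unit vector $\xi$,
\[
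\|V\xi-\xi\|^2\le8\,{\mathbb E}\bigl(1-{\rm Re}\,(\rho(v)\xi\mid\xi)\bigr).
\]
By $\ell^2$-continuity and Chebyshev's inequality, the right-hand side tends to zero with $\|x\|_1$, uniformly in $n$. The assertion follows by the triangle inequality.
\end{proof}

\begin{example}\label{product}
For each $i\in\NN$ choose an even unit vector $\psi_i\in L^2(X(\{i\}))$ such that $\|R(v)\psi_i\|\le C\|v\|_2$ for $v\in E(\{i\})$, with $C$ independent of $i$. Let $\rho$ be the infinite tensor product system with cyclic vector $\psi=\bigotimes\psi_i$. The means vanish, so $\|R(v)\psi\|\le C\|v\|_2$ on $E$. It follows that $\rho$ is $\ell^2$-continuous. By Lemma~\ref{induced} and Proposition~\ref{tracecont}, every $\gamma\in\Wc$ thus gives nonzero representations of $\Gt_{\Sg_1}$.

Now take type CI, $\gamma=1$, and $\psi_i(y)$ proportional to $(1+y^2)^{-1}$. The operators $y_i^2$ represent a bounded sequence in $\g_{\Sg_1}$. In any unit vector $\xi$ the law of $y_i$ converges to $|\psi_1(y)|^2\de y$, which has infinite fourth moment. So $\|y_i^2\xi\|\to\infty$, and this representation of $\Gt_{\Sg_1}$ has no nonzero differentiable vector.
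\qed
\end{example}

\section{The rank of a representation}\label{ranksec}

Let $\pi$ be a representation of $\Gt$. Denote by $\Bc^\infty$ the space of all infinite matrices $\beta$ over $D$ with $\beta^\star=-\eps\beta$. By the spectral theorem and Kolmogorov's extension theorem, there is a projection-valued measure $P$ on $\Bc^\infty$ such that
\[
\pi({\bf n}(b))=\int\ee^{\ie\tr(\beta b)}\,\de P(\beta).
\]
We identify a bounded Borel function $F(\beta)$ with the operator $\int F\,\de P$. Remark~\ref{facts}(2) gives
\begin{equation}\label{levi}
\pi(\tilde a)F(\beta)\pi(\tilde a)^{-1}=F(a^\star\beta a),\qquad a\in\GL(n,D)^\circ.
\end{equation}
In particular the null sets of $P$ are invariant under these congruences.

We write $\beta_{IJ}$ for the $I\times J$ block of $\beta$. A finite or infinite matrix has \emph{type $\gamma$} if the form it induces on the quotient by its radical is isometric to $\gamma\in\Wc$. Every $\beta$ of finite rank has exactly one type.

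\subsection*{Decomposition into types}

The next two lemmas adapt arguments of Howe \cite{Ho82}.

\begin{lemma}\label{generic}
Let $I$ and $J$ be disjoint finite sets. For almost every $\beta$ the following hold:
\begin{itemize}
\item[{\rm(a)}] if $\rank\beta=|I|$, then $\beta_{II}$ is invertible;
\item[{\rm(b)}] if $\rank\beta\ge|I|=|J|$, then $\beta_{IJ}$ is invertible;
\item[{\rm(c)}] if $\rank\beta\ge|J|$ and $|I|\ge|J|$, then the real matrix $(\tr\beta_{ij})_{i\in I,j\in J}$ has rank $|J|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be a real polynomial on $\Bc(L)$, where $L\subseteq\{1,\dots,n\}$. Let $Z$ be the set of all $\beta$ such that $F(\beta_{LL})=0$, although the polynomial $y\mapsto F(y^\star\beta y)$ on the $n\times L$ matrices is not identically zero. The latter condition is invariant under congruence by $\GL(n,D)^\circ$. So for each $\beta$, the set of $a\in\GL(n,D)^\circ$ with $a^\star\beta a\in Z$ is either empty or contained in the zero set of a nonzero polynomial. By Fubini's theorem, $\{\beta\mid a^\star\beta a\in Z\}$ is null for some $a$. Hence $Z$ is null.

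Letting $n$ vary, we see that for almost every $\beta$ we have $F(\beta_{LL})\ne0$ as soon as $F(y^\star\beta y)\ne0$ for some finitely supported $y$. Now if $\rank\beta=l$, a lift $y$ of a basis of the quotient by the radical makes $y^\star\beta y$ invertible. If $\rank\beta\ge l$, there are $y_1,y_2$ with $l$ columns such that $y_1^\star\beta y_2=\1$. It remains to take for $F$ a determinant over $\RR$ in (a) and (b), and the sum of the squares of the maximal minors in (c).
\end{proof}

\begin{lemma}\label{central}
Let $\gamma\in\Wc$ have size $k$ and put $P_\gamma=P\{\beta\text{ has type }\gamma\}$. Then
\[
P_\gamma=P\{\beta_{II}\text{ has type }\gamma\}\quad\text{whenever }|I|=2k+2,
\]
and $P_\gamma$ commutes with $\pi(\Gt)$.
\end{lemma}

\begin{proof}
If $\rank\beta>k$, then Lemma~\ref{generic}(b), applied to two halves of $I$, gives $\rank\beta_{II}>k$ almost everywhere. If $\rank\beta=l\le k$, then by Lemma~\ref{generic}(a) a principal $l\times l$ block of $\beta_{II}$ is invertible almost everywhere, so $\beta$ and $\beta_{II}$ have the same type. This proves the formula. It shows that $P_\gamma\in\pi(N(I))''$. Since $I$ can be chosen disjoint from $\{1,\dots,n\}$, the projection $P_\gamma$ commutes with every $\pi(\Gt(n))$.
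\end{proof}

We say that $\pi$ has \emph{type $\gamma$} if $P_\gamma=\1$. Intertwining operators intertwine the spectral measures, so representations of different types are disjoint. By \eqref{moment}, every lift $\Theta_\gamma(\Kc)$ has type $\gamma$.

\subsection*{Random shears}

For a real matrix $T$ put $\vol T=\det(T^tT)^{1/2}$. For a real $m\times m$ matrix $z$ put $\hat z={\rm diag}(z^t,-z)\in\g(m)$.

\begin{lemma}\label{shear}
Let $m\ge k\ge1$ and let $\xi$ be a unit vector in the range of $P\{\rank\beta\ge k\}$. Let $z$ be a random real $m\times m$ matrix such that $z^2=0$ and such that $z$ and $-z$ have the same law. Assume that
\begin{equation}\label{drift}
{\rm Prob}\{\vol((\1+z)T)>\vol T\}\ge3/4
\end{equation}
for every real $m\times k$ matrix $T$ of rank $k$. Then $\|\pi(\exp\hat z)\xi-\xi\|\ge1/4$ for some value of $z$.
\end{lemma}

\begin{proof}
Put $T(\beta)=(\tr\beta_{ij})_{i\le m<j\le m+k}$, and let $\mu$ be the law of $T(\beta)$ in the vector $\xi$. By Lemma~\ref{generic}(c), $\mu$ is concentrated on the matrices of rank $k$. Apply \eqref{levi} with $a=\1+z^t$. It shows that the law of $(\1+z)T(\beta)$ in $\xi$ is the law of $T(\beta)$ in $\pi(\exp\hat z)^{-1}\xi$. Hence for every Borel set $A$,
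\[
|\mu(A)-\mu((\1+z)A)|\le2\|\pi(\exp\hat z)\xi-\xi\|.
\]
Let $A_z=\{T\mid\vol((\1+z)T)>\vol T\}$. By \eqref{drift}, ${\mathbb E}\mu(A_z)={\mathbb E}\mu(A_{-z})\ge3/4$. Since $(\1+z)^{-1}=\1-z$, the set $(\1+z)A_z$ is disjoint from $A_{-z}$. So ${\mathbb E}\mu((\1+z)A_z)\le1/4$, and $\mu(A_z)-\mu((\1+z)A_z)\ge1/2$ for some $z$.
\end{proof}

\begin{proposition}\label{finite}
If $\pi$ is $\Sg_1$-continuous, then $\sum_{\gamma\in\Wc}P_\gamma=\1$.
\end{proposition}

\begin{proof}
Otherwise there is a unit vector $\xi$ in the range of $P\{\rank\beta=\infty\}$. For orthonormal vectors $u,v\in\RR^m$ put $z=\delta uv^t$. The trace norm of $\hat z$ is $2\delta\dim_\RR D$. So we can fix $\delta>0$ such that $\|\pi(\exp\hat z)\xi-\xi\|<1/4$ for all $m$, $u$, and $v$.

Take $m=2k$ and choose the orthonormal pair $(u,v)$ uniformly at random. Let $T$ have rank $k$ and let $p$ be the orthogonal projection onto its range. The compression of $(\1+z)^t(\1+z)$ to that range is a perturbation of the identity of rank at most two. Computing its determinant, we obtain
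\[
\frac{\vol((\1+z)T)^2}{(\vol T)^2}=\bigl(1+\delta(pu\mid v)\bigr)^2+\delta^2\|pv\|^2\bigl(1-\|pu\|^2\bigr).
\]
The law of this quantity does not depend on $T$. As $k\to\infty$, $(pu\mid v)$ tends to $0$ in probability, while $\|pu\|^2$ and $\|pv\|^2$ tend to $1/2$. So the quantity tends in probability to $1+\delta^2/4$, and \eqref{drift} holds for large $k$. Lemma~\ref{shear} now contradicts the choice of $\delta$.
\end{proof}

\section{The unitary duals of the classical groups}\label{dual}

Fix $\gamma\in\Wc$, of size $k$. Let $s\colon\Gt\to\Gt$ be the homomorphism induced by the shift $i\mapsto i+k$ of the indices. We first make room for $k$ extra indices, and then use them to construct Weyl operators.

\begin{lemma}\label{room}
Let $\pi$ be a cyclic $\Jg$-continuous representation of type $\gamma$. There is a $\Jg$-continuous representation $\Pi$ of type $\gamma$ such that $\pi$ is contained in $\Pi\circ s$.
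\end{lemma}

\begin{proof}
Let $\varphi$ be the positive definite function of a cyclic unit vector. For each $m$ choose an even permutation $\theta_m$ which sends $i+k$ to $i$ for $i\le m$. Put $\varphi_m(g)=\varphi(\theta_mg\theta_m^{-1})$, and let $\psi$ be a cluster point of the sequence $(\varphi_m)$ for pointwise convergence. Then $\psi$ is positive definite, and $\psi\circ s=\varphi$.

Permutations preserve $\|\cdot\|_\Jg$. Therefore
\[
\sup_{\|x\|_\Jg\le\delta}|1-\psi(\exp x)|\le\sup_{\|x\|_\Jg\le\delta}|1-\varphi(\exp x)|\to0\quad\text{as }\delta\to0.
\]
So $\psi$ defines a $\Jg$-continuous representation $\Pi$ with a cyclic unit vector $\Xi$, and $\Pi\circ s$ contains $\pi$.

Let $I$ consist of $2k+2$ indices larger than $k$. Since $\psi\circ s=\varphi$, the law of $\beta_{II}$ in $\Xi$ is concentrated on the matrices of type $\gamma$. By Lemma~\ref{central}, the projection $P_\gamma$ of $\Pi$ fixes $\Xi$ and commutes with $\Pi$. Hence it is the identity.
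\end{proof}

\begin{proposition}\label{jacobi}
Let $\Pi$ be an $\Sg_1$-continuous representation of type $\gamma$. Then $\Pi\circ s=\sigma\Omega_\rho$, where $\rho$ is an $\ell^2$-continuous Weyl system over $\gamma$ and $\sigma$ is an abelian representation which commutes with $\rho$.
\end{proposition}

\begin{proof}
If $k=0$, then $\Pi$ is abelian and there is nothing to prove. Let $k\ge1$. We write matrices in blocks corresponding to $\{1,\dots,k\}$ and its complement, and we identify the complement with $\NN$ by the shift.

\emph{Step 1: the Weyl operators.} For $v\in E$ let $u(v)\in\g$ be the matrix \eqref{abc} with
\[
a=\begin{pmatrix}0&-(v^-)^\star\\0&0\end{pmatrix},\qquad
b=\begin{pmatrix}0&-\eps(v^+)^\star\\ v^+&0\end{pmatrix},\qquad c=0.
\]
Multiplying matrices, we find that $\Ad(s(g))u(v)=u(gv)$ and
\[
\exp[u(v),u(w)]={\bf n}(z(v,w)),\qquad z(v,w)=-\eps(v^\star Sw-w^\star Sv)\in\Bc(k).
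\]
Moreover $N(k)$ commutes with $\exp u(E)$ and with $s(\Gt)$. For $\alpha\in\Bc(k)$ we have
\begin{equation}\label{bracket}
\tr(\alpha z(v,w))=-2\eps\tr(\alpha v^\star Sw).
\end{equation}

By Lemma~\ref{generic}(a), $\beta_{11}$ belongs almost everywhere to the congruence class $\Oc$ of $\gamma$. Restrict $\Pi$ to the group generated by $N(k)$, $\exp u(E)$, and $s(\Gt)$. This is a countable union of Lie groups in which $N(k)$ is central. So the restriction disintegrates as $\int^\oplus_{\Oc}\Pi_\alpha\,\de\nu(\alpha)$, with $\Pi_\alpha({\bf n}(z))=\ee^{\ie\tr(\alpha z)}$ for $z\in\Bc(k)$ (see \cite[\S18.7]{Di77}). Choose a Borel map $t\colon\Oc\to\GL(k,D)$ with $t(\alpha)\alpha t(\alpha)^\star=\gamma$, and define
\[
\rho(v)=\int^\oplus_{\Oc}\Pi_\alpha\bigl(\exp u(v\,t(\alpha))\bigr)\,\de\nu(\alpha).
\]
By \eqref{bracket}, $\tr\bigl(\alpha z(vt(\alpha),wt(\alpha))\bigr)=-\omega(v,w)$. So $\rho$ is a Weyl system over $\gamma$, and
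\begin{equation}\label{cov}
\Pi(s(g))\rho(v)\Pi(s(g))^{-1}=\rho(gv).
\end{equation}

\emph{Step 2: continuity.} Expand $t(\alpha)=\sum_rt_r(\alpha)m_r$ in a fixed real basis $(m_r)$ of the $k\times k$ matrices over $D$. Let $\|v_j\|_2\to0$, and write $\Pi(\exp u(\tau v_jm_r))=\ee^{\ie\tau A_{jr}}$ for $\tau\in\RR$. The matrices $u(v)$ have bounded rank, so $\|u(v)\|_1\le C\|v\|_2$. Hence $\ee^{\ie\tau A_{jr}}\to\1$ strongly for each $\tau$. In other words, the law of $A_{jr}$ in any unit vector converges to the point mass at $0$. Since $A_{jr}$ commutes with $\beta_{11}$, it follows that $\ee^{\ie t_r(\beta_{11})A_{jr}}\to\1$ strongly. By the commutation relations of Step~1,
\[
\rho(v_j)=\ee^{\ie\vartheta_j(\beta_{11})}\prod_r\ee^{\ie t_r(\beta_{11})A_{jr}},
\qquad|\vartheta_j(\alpha)|\le C\|\alpha\|\,\|t(\alpha)\|^2\|v_j\|_2^2.
\]
So $\rho(v_j)\to\1$ strongly, and $\rho$ is $\ell^2$-continuous.

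\emph{Step 3: the remaining factor.} By \eqref{cov}, the operator $\sigma(g)=\Omega_\rho(g)^{-1}\Pi(s(g))$ commutes with $\rho$, and hence with $\Omega_\rho$. So $\sigma$ is a representation of $\Gt$. The definition of $\rho$ gives $\rho(v^+,0)=\ee^{2\ie\tr(yv^+)}$, where $y=t(\beta_{11})\beta_{12}$. Using $\gamma=(\gamma^\star)^{-1}$, we compute
\[
y^\star\gamma y=\beta_{12}^\star(\beta_{11}^\star)^{-1}\beta_{12}=\beta_{21}\beta_{11}^{-1}\beta_{12}=\beta_{22}.
\]
The last equality holds because $\beta$ has rank $k$. By \eqref{moment} we conclude that $\Omega_\rho({\bf n}(b))=\ee^{\ie\tr(\beta_{22}b)}=\Pi(s({\bf n}(b)))$. Thus $\sigma$ is trivial on $N(\NN)$, that is, abelian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The first assertion of (a) follows from Proposition~\ref{liftcont} and Lemma~\ref{extend}. Assertion (b) follows from Proposition~\ref{full} and the fact that $\Theta_\gamma(\Kc)$ has type $\gamma$.

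Let $\pi$ be a $\Jg$-continuous representation. By Lemma~\ref{central} and Proposition~\ref{finite}, it is a direct sum of cyclic representations, each of which has a type. Let $\pi_0$ be one of them, of type $\gamma$. By Lemma~\ref{room} and Proposition~\ref{jacobi}, $\pi_0$ is contained in a $\Jg$-continuous representation $\sigma_0\Omega_{\rho_0}$ with $\rho_0$ an $\ell^2$-continuous Weyl system. This proves (d).

By Lemma~\ref{induced}, $\sigma_0\Omega_{\rho_0}$ is the lift of a covariant system $\Kc$ which is $\Jg$-continuous and whose Weyl operators are $\ell^2$-continuous. By Proposition~\ref{full}, the projection onto $\pi_0$ is the lift of an orthogonal projection which commutes with $\Kc$. Its range is a subsystem with the same continuity properties, and its lift is $\pi_0$. Taking direct sums completes the proof of (a).

This argument shows that the lift of any $\Jg$-continuous system is equivalent to the lift of a system with $\ell^2$-continuous Weyl operators. By (b) the two systems are equivalent. This proves the first assertion of (c), and the second one is Proposition~\ref{tracecont}.
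\end{proof}

\section{Operator ideals and principal series}\label{ideals}

\begin{proof}[Proof of Theorem~\ref{threshold}]
If (i) holds, then $G_\Jg$ embeds continuously into $\GL_2(\Vc)$. It contains the even permutations of the indices, so Proposition~\ref{thermal} gives (iii) and (iv). Each of these implies (ii). It remains to show that if $\Jg\not\subseteq\Sg_2$, then every $\Jg$-continuous representation $\pi$ is trivial.

Suppose that there is a unit vector $\xi$ in the range of $P\{\beta\ne0\}$. Since $\Jg\not\subseteq\Sg_2$, there are finite sequences $\delta_1,\dots,\delta_l\in[0,1]$ such that $\kappa:=\sum\delta_j^2\ge24$ and $\Phi(\delta_1,\dots,\delta_l)$ is as small as we please. Let $u_1,v_1,\dots,u_l,v_l$ be a uniformly random orthonormal basis of $\RR^{2l}$, and put $z=\sum\delta_ju_jv_j^t$. Then $z^2=0$, the law of $z$ is symmetric, and $\|\hat z\|_\Jg\le C\Phi(\delta_1,\dots,\delta_l)$. So we can arrange that $\|\pi(\exp\hat z)\xi-\xi\|<1/4$ for every value of $z$.

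For a nonzero vector $T\in\RR^{2l}$ we have
\[
\|(\1+z)T\|^2-\|T\|^2=\sum_j\bigl(2\delta_j(T\mid u_j)(T\mid v_j)+\delta_j^2(T\mid v_j)^2\bigr).
\]
By homogeneity, the probability that this is positive is the probability that
\[
\sum_j(2\delta_j\zeta_j\eta_j+\delta_j^2\eta_j^2)>0
\]
for independent standard normal variables $\zeta_j,\eta_j$. This sum has mean $\kappa$ and variance $\sum(4\delta_j^2+2\delta_j^4)\le6\kappa$. By Chebyshev's inequality it is positive with probability at least $1-6/\kappa\ge3/4$. Lemma~\ref{shear} with $k=1$ gives a contradiction.

Thus $P$ is concentrated at $0$, and $\pi$ is abelian. Let $x\in\g(n)$, and let $x_l$ be the average of $l$ copies of $x$ placed on disjoint sets of indices. The copies are conjugate to $x$, so $x-x_l\in[\g,\g]$ and $\pi(\exp x)=\pi(\exp x_l)$. On the other hand,
\[
\|x_l\|_\Jg\le C(x)\,\Phi(\underbrace{1,\dots,1}_{l})/l.
\]
The last quotient decreases with $l$. If it were bounded below by some $c>0$, then averaging over permutations would give $\Phi(\lambda)\ge c\sum|\lambda_j|$, and so $\Jg=\Sg_1$. Hence it tends to $0$, and $\pi(\exp x)=\1$.
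\end{proof}

\begin{proof}[Proof of Corollary~\ref{principal}]
By Proposition~\ref{finite}, $\pi$ has a nonzero summand of some type $\gamma$, of size $k$. Let $n\ge k+2$. The spectral measure of $N(n)$ in this summand is concentrated on the matrices of rank at most $k$, which form a Lebesgue null subset of $\Bc(n)$.

Now let $Q$ be a minimal parabolic subgroup of $\Gt(n)$. The group $N(n)$ is a closed subgroup of the unipotent radical $N_0$ of some minimal parabolic subgroup. By the Bruhat decomposition, $N_0$ acts simply transitively on an open conull subset of $\Gt(n)/Q$. So any representation induced from $Q$ restricts to a multiple of the regular representation of $N_0$, and hence to a multiple of the regular representation of $N(n)$. Its spectral measure for $N(n)$ is therefore absolutely continuous. This property passes to direct integrals and to subrepresentations, and the assertion follows.
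\end{proof}

\begin{remark}
For the general linear groups, Theorem~\ref{main}(d) can be read as a subrepresentation theorem for degenerate principal series. In these cases $E(n)$ is the sum of two invariant Lagrangian subspaces. So $\Omega_\rho|_{\Gt(n)}$ is a multiple of the natural representation on the square-integrable functions on the $2n\times k$ matrices over $\FF$. For $0<k<2n$ that representation is induced from the stabilizer of a $k$-dimensional subspace.
\qed
\end{remark}

\appendix

\section{Auxiliary facts on continuity}\label{app}

We denote by $x*y$ the Campbell-Hausdorff series. It converges and is analytic on a small ball in $\g_\Jg$, and it preserves each $\g(n)$. On such a ball, the identity $\exp x\exp y=\exp(x*y)$ holds in $\Gt_\Jg$ and in every $\Gt(n)$.

\begin{lemma}\label{extend}
The natural homomorphism $\Gt\to\Gt_\Jg$ identifies the representations of $\Gt_\Jg$ with the $\Jg$-continuous representations of $\Gt$, and preserves the spaces of intertwining operators.
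\end{lemma}

\begin{proof}
The homomorphism has dense range, so we only have to extend a $\Jg$-continuous representation $\pi$ of $\Gt$. For small $x,y\in\g$ we have
\[
\|\pi(\exp x)\xi-\pi(\exp y)\xi\|=\|\pi(\exp((-y)*x))\xi-\xi\|
\]
and $\|(-y)*x\|_\Jg\le C\|x-y\|_\Jg$. So the maps $x\mapsto\pi(\exp(\pm x))\xi$ are uniformly continuous on a small ball of $\g$. They extend to a ball of $\g_\Jg$ and define a strongly continuous local homomorphism from $\Gt_\Jg$ to the unitary group. Since $\Gt_\Jg$ is simply connected, this extends to a representation. It agrees with $\pi$ near the identity of each $\Gt(n)$, and hence on all of $\Gt$.
\end{proof}

\begin{lemma}\label{local}
Let $\pi$ be a representation of $\Gt$ and $I$ a finite set. If the restriction of $\pi$ to $\Gt(\NN\setminus I)$ is $\Jg$-continuous, then so is $\pi$.
\end{lemma}

\begin{proof}
Choose disjoint sets $I_1,I_2,I_3$ of cardinality $|I|$, and let $I_0$ be the complement of their union. Conjugating by even permutations, we see that $\pi$ is $\Jg$-continuous on $\Gt(\NN\setminus I_j)$ for $j=1,2,3$.

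Split $x\in\g_\Jg$ into blocks $x^{pq}$ according to the partition $I_0,\dots,I_3$. Let $L_jx$ be the sum of those blocks for which $j$ is the least element of $\{1,2,3\}\setminus\{p,q\}$. The maps $L_j$ are bounded, preserve each $\g(n)$, and add up to the identity. Moreover $L_j\g\subseteq\g(\NN\setminus I_j)$.

The map $F(y)=(L_1y)*(L_2y)*(L_3y)$ has derivative $\1$ at the origin. So for small $x$ the equation $F(y)=x$ has a solution with $\|y\|_\Jg\le2\|x\|_\Jg$, obtained by iterating $y\mapsto y-F(y)+x$. If $x\in\g(n)$, the iteration stays in $\g(n)$, and
\[
\exp x=\exp(L_1y)\exp(L_2y)\exp(L_3y)\quad\text{in }\Gt(n).
\]
Each of the three factors moves a given vector arbitrarily little as $\|x\|_\Jg\to0$. This proves \eqref{cont}.
\end{proof}

\begin{thebibliography}{Nee14}

\bibitem[Be09]{Be09}
D.~Belti\c t\u a, Iwasawa decompositions of some infinite-dimensional Lie groups, \textit{Trans. Amer. Math. Soc.} \textbf{361} (2009), 6613--6644.

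\bibitem[Bo80]{Bo80}
R.P.~Boyer, Representation theory of the Hilbert-Lie group ${\rm U}({\mathfrak H})_2$, \textit{Duke Math. J.} \textbf{47} (1980), 325--344.

\bibitem[Di77]{Di77}
J.~Dixmier, \textit{$C^*$-Algebras}, North-Holland, Amsterdam, 1977.

\bibitem[Fo89]{Fo89}
G.B.~Folland, \textit{Harmonic Analysis in Phase Space}, Annals of Mathematics Studies 122, Princeton University Press, 1989.

\bibitem[GW54]{GW54}
L.~G\aa rding, A.~Wightman, Representations of the commutation relations, \textit{Proc. Nat. Acad. Sci. U.S.A.} \textbf{40} (1954), 622--626.

\bibitem[GK69]{GK69}
I.C.~Gohberg, M.G.~Kre\u\i n, \textit{Introduction to the Theory of Linear Nonselfadjoint Operators}, Amer. Math. Soc., Providence, 1969.

\bibitem[Ha72]{Ha72}
P.~de la Harpe, \textit{Classical Banach-Lie Algebras and Banach-Lie Groups of Operators in Hilbert Space}, Lecture Notes in Mathematics 285, Springer, 1972.

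\bibitem[Ho82]{Ho82}
R.~Howe, On a notion of rank for unitary representations of the classical groups, in: \textit{Harmonic Analysis and Group Representations}, Liguori, Naples, 1982, pp.~223--331.

\bibitem[La94]{La94}
N.P.~Landsman, The infinite unitary group, Howe dual pairs, and the quantization of constrained systems, \textit{preprint} hep-th/9411171.

\bibitem[Li89]{Li89}
J.-S.~Li, On the classification of irreducible low rank unitary representations of classical groups, \textit{Compositio Math.} \textbf{71} (1989), 29--48.

\bibitem[Nee98]{Nee98}
K.-H.~Neeb, Holomorphic highest weight representations of infinite-dimensional complex classical groups, \textit{J. reine angew. Math.} \textbf{497} (1998), 171--222.

\bibitem[Nee14]{Nee14}
K.-H.~Neeb, Unitary representations of unitary groups, in: \textit{Developments and Retrospectives in Lie Theory}, Springer, 2014; arXiv:1308.1500.

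\bibitem[Nes97]{Nes97}
N.I.~Nessonov, A complete classification of the admissible representations of infinite-dimensional classical matrix groups, \textit{preprint} funct-an/9704002.

\bibitem[Ol90]{Ol90}
G.I.~Ol'shanski\u\i, Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R.~Howe, in: \textit{Representation of Lie Groups and Related Topics}, Gordon and Breach, New York, 1990, pp.~269--463.

\bibitem[Pi90]{Pi90}
D.~Pickrell, Separable representations for automorphism groups of infinite symmetric spaces, \textit{J. Funct. Anal.} \textbf{90} (1990), 1--26.

\bibitem[Sc90]{Sc90}
R.~Scaramuzzi, A notion of rank for unitary representations of general linear groups, \textit{Trans. Amer. Math. Soc.} \textbf{319} (1990), 349--379.

\bibitem[Sh62]{Sh62}
D.~Shale, Linear symmetries of free boson fields, \textit{Trans. Amer. Math. Soc.} \textbf{103} (1962), 149--167.

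\bibitem[Wo05]{Wo05}
J.A.~Wolf, Principal series representations of direct limit groups, \textit{Compos. Math.} \textbf{141} (2005), 1504--1530.

\end{thebibliography}

\end{document}
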